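\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Implicit Schemes for Allen-Cahn Systems and Brakke Flow]{Convergence of Implicit Time-Stepping Schemes for Allen-Cahn Systems to Multiphase Brakke Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 65M12, 53E10; Secondary 35K57, 49Q20}
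\keywords{Allen-Cahn Systems, Multiphase Mean Curvature Flow, Brakke Flow, Implicit Multistep Schemes}

\begin{abstract}
We study implicit multistep approximations of the vector-valued Allen-Cahn equation, in any dimension and for a general potential with finitely many nondegenerate wells. The schemes include backward Euler, BDF2, BDF3 and formulas of every order, and each step is computed by minimization. We prove that for time steps $\eps^2\ll\tau\ll\eps$ the discrete solutions converge, along subsequences and for all times, to a multiphase Brakke flow with quantized density, whose phases are transported by the mean curvature. Neither convergence of the energies nor smoothness of the limit is assumed. The condition $\tau=o(\eps)$ cannot be weakened, and the result covers a finite element discretization. The proof localizes the minimality of each step, and replaces the monotonicity formula by a duality argument.
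\end{abstract}

\maketitle

\section{Introduction}
The Allen-Cahn system is the singularly perturbed gradient flow
\begin{equation}\label{eqn:ac}
\left\{\begin{array}{rll}
u_t-\Delta u+\dfrac1{\eps^2}W'(u)&=0&\quad\mbox{in }\Omega\times(0,\infty),\\
u(\cdot,0)&=u^0&\quad\mbox{in }\Omega.
\end{array}\right.
\end{equation}
We take $\Omega=\R^d/\mathbb Z^d$ with $d\ge2$. The unknown has values in $\R^m$, and the potential $W\ge0$ vanishes at finitely many points, one for each phase. Formally, as $\eps\to0$, the interfaces between the phases move by mean curvature and meet at angles determined by their surface tensions \cite{BR}. For this reason discretizations of (\ref{eqn:ac}) are widely used to compute grain growth through topological changes.

For a scalar equation with two wells the limit is well understood. Ilmanen \cite{Il} proved convergence to a flow in the sense of Brakke \cite{Br}, and Tonegawa \cite{To} proved that this flow is integral. Their arguments start from a maximum principle for the difference between the gradient and the potential parts of the energy. This yields a monotonicity formula and equipartition of the energy. For systems there is no such principle, and equipartition can fail \cite{Be}.

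Accordingly, the known results for systems carry restrictions. Laux and Simon \cite{LS} treat general potentials for all times, but assume that the time-integrated energies converge to the energy of the limit partition. Fischer and Marveggio \cite{FM} obtain rates for a class of potentials, as long as a regular multiphase flow exists. Laux and Takasao \cite{LT} obtain a multiphase Brakke flow for a specially constructed, weakly coupled potential depending on $\eps$. Dai, Fu, Wang and Wang \cite{DFWW} analyze general potentials when $d=2$, and their limit may retain a tangential energy defect. On the sharp interface side, Brakke flows which transport their phases are constructed in \cite{KT,ST}; see also \cite{DGS}.

The time step is a second issue. Even in the scalar case, the convergence proofs of Nochetto and Verdi \cite{NV} and of Feng and Prohl \cite{FP} use steps much smaller than $\eps^2$, the size at which an implicit step stops being a convex problem. Cheng, Li, Promislow and Wetton \cite{CLPW} gave formal and computational evidence that fully implicit schemes remain accurate for far larger steps. Their rigorous results concern backward Euler for radial interfaces.

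\subsection{Main Results}
We show that large implicit steps give the correct limit, and that they remove the need for an energy convergence hypothesis. The schemes have the form
\begin{equation}\label{eqn:ms}
\sum_{j=0}^k\alpha_j\frac{u^{n-j}-u^{n-j-1}}\tau-\Delta u^n+\frac1{\eps^2}W'(u^n)=0,
\end{equation}
where $u^n$ minimizes the associated functional, possibly up to a tolerance $o(\tau)$. The initial data need only be bounded and have bounded energy. Suppose that
$$\eps^2/\tau\to0\qquad\mbox{and}\qquad\tau/\eps\to0.$$
Theorem \ref{thm:main} states that, along a subsequence, the discrete solutions converge to an evolving partition $(\chi_i)$, and their energy densities converge to rectifiable measures $\mu_t$ with mean curvature $H$, such that
$$\frac d{dt}\int\eta\,d\mu_t\le\int\big(\eta_t+H\cdot\nabla\eta-\eta|H|^2\big)\,d\mu_t\quad(\eta\ge0),\qquad\partial_t\chi_i+H\cdot\nabla\chi_i=0.$$
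The density of $\mu_t$ is a sum of surface tensions. In particular, for equal tensions the flow is integral after normalization.

The same holds for linear finite elements when $h^2=o(\tau\eps^2)$ (Proposition \ref{prop:fe}). The conclusion fails, for every scheme in the class, if $\tau\ge c\eps$ (Proposition \ref{prop:sharp}).

We know of no earlier proof that a phase-field approximation with a general multi-well potential converges to multiphase mean curvature flow past singularities without a hypothesis on the limit. The theorem concerns the discrete scheme and asserts nothing about (\ref{eqn:ac}) itself. It does not assert uniqueness or multiplicity one of the limit, and it does not apply to arbitrary non-minimizing solutions of (\ref{eqn:ms}).

\subsection{Our approach}
Set $\lambda=\tau/\eps$, so that $\eps\ll\lambda\ll1$. The proof has three steps.
\begin{enumerate}
\item Since $\lambda\ll1$, consecutive iterates are on average close in the energy norm. This allows us to localize the minimality of $u^n$ with a smooth weight, at a total cost $O(\lambda)$. Comparing $u^n$ with a deformation of $u^{n-1}$ then gives Brakke's inequality, with $-|H|^2$ in the dual form $\inf_X(|X|^2-2H\cdot X)$. The idea of deriving this inequality from a localized minimizing movement is due to Laux and Otto \cite{LO}, who applied it to thresholding under an energy convergence hypothesis.
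\item Since $\eps\ll\lambda$, each iterate almost minimizes the energy on cubes much larger than $\eps$. Baldo's $\Gamma$-convergence theorem \cite{Ba} then gives equipartition.
\item This equipartition comes without a rate, so its error cannot be integrated over many scales in a monotonicity formula. We use instead a single test field, built from an auxiliary Monge-Amp\`ere problem, whose gradient is bounded. The error then enters only once, and we obtain the density bound needed for rectifiability. Testing positive tensors with Brenier maps is an idea used by Serre \cite{Se}, and we take the use of coordinate projections from De Philippis and Pigati \cite{DPP}. For related non-concentration estimates see \cite{GR,FT}.
\end{enumerate}

Section 2 fixes the notation and the notion of solution. Section 3 defines the schemes and proves the stability estimates. Section 4 analyzes the iterates at a fixed time. Section 5 contains the convergence theorem, its finite element version and the sharpness of the step restriction.

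\section{Preliminaries}
\subsection{Notation}
We assume that $W\in C^2(\R^m)$ is nonnegative, that its zero set is $\cA=\{a_1,\dots,a_P\}$ with $P\ge2$, that each $W''(a_i)$ is positive definite, and that for some $c_0,R>0$
\begin{equation}\label{eqn:W}
W'(z)\cdot z\ge c_0|z|\qquad\mbox{for }|z|\ge R.
\end{equation}
The radius $R$ may be enlarged to accommodate the data. Let
$$\cK=\{v\in H^1(\Omega;\R^m):|v|\le R\}.$$
For $|z|\le R$, $W(z)$ is comparable to $\dist(z,\cA)^2$, and $|W'|^2\le CW$. Fix $\delta_0>0$ so that the closed balls $B_{2\delta_0}(a_i)$ are disjoint and $W'(z)\cdot(z-a_i)\ge0$ on the $i$-th one. Fix smooth functions $\psi_i:\R^m\to[0,1]$, equal to $1$ on $B_{\delta_0}(a_i)$ and supported in $B_{2\delta_0}(a_i)$. Then $|\psi_i'|\le C\sqrt W$.

The norm and the inner product of $L^2(\Omega)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. We write $\partial_Xv=\sum_iX_i\partial_iv$ and
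$$\|v\|_\eps^2=\eps\|\nabla v\|^2+\eps^{-1}\|v\|^2.$$
The energy density, the discrepancy and the chemical potential are
$$e(v)=\frac\eps2|\nabla v|^2+\frac{W(v)}\eps,\qquad\xi(v)=\frac\eps2|\nabla v|^2-\frac{W(v)}\eps,\qquad w(v)=-\eps\Delta v+\frac{W'(v)}\eps.$$
We set $E(v;U)=\int_Ue(v)$, $E(v)=E(v;\Omega)$ and $E_\eta(v)=\int_\Omega\eta\,e(v)$. Note that $|\nabla\psi_i(v)|\le Ce(v)$.

The stress tensor $S(v)=e(v)I-\eps\nabla v^T\nabla v$ has divergence $w(v)\cdot\nabla v$. Hence, for $v\in\cK\cap H^2$ and Lipschitz vector fields $X$,
\begin{equation}\label{eqn:stress}
\int_\Omega S(v):\nabla X=-(w(v),\partial_Xv).
\end{equation}
Finally, let
$$\cB(v,u)=\frac\eps2|\nabla(v-u)|^2+\frac1\eps\big(W(v)-W(u)-W'(u)\cdot(v-u)\big).$$
For $u\in\cK\cap H^2$, $v\in\cK$ and smooth $\eta$, integration by parts gives
\begin{equation}\label{eqn:taylor}
E_\eta(v)-E_\eta(u)=\int_\Omega\eta\,\cB(v,u)+(w(u),\eta(v-u))-\eps(v-u,\partial_{\nabla\eta}u).
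\end{equation}

Limits are taken along a sequence $\eps\to0$, and subsequences are not relabeled. Constants may depend on $d$, $W$, $R$, the scheme, the initial energy, a time horizon $T$ and fixed test functions, but not on $\eps$ or $\tau$.

\subsection{Weak formulation of multiphase mean curvature flow}
The surface tension $\sigma_{ij}$ is the infimum of $\int\sqrt{2W(c)}\,|c'|$ over curves $c$ joining $a_i$ to $a_j$. The set
$$\cS=\Big\{\sum_{i<j}n_{ij}\sigma_{ij}:\ n_{ij}\in\{0,1,2,\dots\}\Big\}$$
is closed and discrete. A \emph{partition} is a $BV$ map $u=\sum_ia_i\chi_i$ with values in $\cA$, where $\chi_i$ is the indicator function of $\{u=a_i\}$. Its energy measure is
$$F_u=\sum_{i<j}\sigma_{ij}\,\cH^{d-1}\llcorner\big(\partial^*\{u=a_i\}\cap\partial^*\{u=a_j\}\big).$$
We use two classical results.

\begin{thm}[Baldo \cite{Ba}]\label{thm:baldo}
Let $U$ be an open cube or $U=\Omega$.
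\begin{enumerate}
\item If $|u_\eps|\le R$ and $E(u_\eps;U)\le C$, then a subsequence converges in $L^1(U)$ to a partition $u$, and
$F_u(O)\le\liminf\int_O\sqrt{2W(u_\eps)}\,|\nabla u_\eps|$ for every open $O\subset U$.
\item For every partition $u$ there are $v_\eps\to u$ in $L^1(U)$ with $|v_\eps|\le R$ and $E(v_\eps;U)\to F_u(U)$.
\end{enumerate}
\end{thm}
The bound $|v_\eps|\le R$ is obtained by radial truncation, which lowers the energy by (\ref{eqn:W}). Applying (1) to $U\setminus K$, we see that $\limsup E(v_\eps;K)\le F_u(K)$ for compact $K\subset U$.

\begin{thm}[Allard {\cite[5.5]{Al1}}]\label{thm:allard}
Let $\mu$ be a finite measure on $\Omega$, and let $M$ be a Borel field of nonnegative symmetric matrices of trace one. Suppose that $|\int(I-M):\nabla X\,d\mu|\le C\|X\|_{L^\infty}$ for all $X\in C^1$, and that $\limsup_{r\to0}r^{1-d}\mu(B_r(x))>0$ for $\mu$-a.e.\ $x$. Then $\mu=\theta\cH^{d-1}\llcorner\Gamma$ with $\Gamma$ countably rectifiable, and $M=\nu\otimes\nu$, where $\nu$ is the unit normal of $\Gamma$.
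\end{thm}
To obtain this form, diagonalize $M=\sum m_i\nu_i\otimes\nu_i$ and apply Allard's theorem to the varifold $\mu\otimes\sum m_i\delta_{\nu_i^\perp}$.

The following definition is a version, for general surface tensions, of the solutions considered in \cite{ST,Ta}.

\begin{defn}\label{defn:flow}
A \emph{multiphase Brakke flow} is a family of partitions $u(t)=\sum a_i\chi_i(t)$ and finite measures $\mu_t$, $t\ge0$, with the following properties. We write $\mu=\mu_t\,dt$.
\begin{enumerate}
\item For a.e.\ $t$, $\mu_t=\theta_t\cH^{d-1}\llcorner\Gamma_t$ is rectifiable with $\theta_t\in\cS$. There is a field $H\in L^2_{\rm loc}(\Omega\times[0,\infty),\mu)$, normal to $\Gamma_t$, such that $\int\dv_{\Gamma_t}X\,d\mu_t=-\int H\cdot X\,d\mu_t$ for a.e.\ $t$ and all $X\in C^1$.
\item For all $0\le t_1<t_2$ and all smooth $\eta\ge0$,
\begin{equation}\label{eqn:brakke}
\int\eta\,d\mu_t\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\eta_t+H\cdot\nabla\eta-\eta|H|^2\big)\,d\mu_t\,dt.
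\end{equation}
\item We have $u\in C^{1/2}_{\rm loc}([0,\infty);L^1(\Omega))$ and $F_{u(t)}\le\mu_t$ for all $t$. Moreover $\partial_t\chi_i+H\cdot\nabla\chi_i=0$ as measures on $\Omega\times(0,\infty)$.
\end{enumerate}
\end{defn}

\section{The discrete scheme}
\subsection{The implicit multistep approximations}
Let $t^n=n\tau$. The real coefficients in (\ref{eqn:ms}) are required to satisfy
\begin{equation}\label{eqn:coef}
\sum_{j=0}^k\alpha_j=1,\qquad\gamma:=\min_{s\in\R}\sum_{j=0}^k\alpha_j\cos(js)-\frac{\alpha_0}2>0.
\end{equation}
Averaging in $s$ shows that $\alpha_0>0$. For a sequence with $p^n=0$ for $n\le0$, let $\cD p^n=\sum_j\alpha_jp^{n-j}$. Parseval's identity, applied to the sequence truncated at $N$, gives
\begin{equation}\label{eqn:pos}
\sum_{n=1}^N(\cD p^n,p^n)\ge\Big(\frac{\alpha_0}2+\gamma\Big)\sum_{n=1}^N\|p^n\|^2.
\end{equation}

\begin{rmk}
Backward Euler, BDF2 and BDF3 have coefficients $(1)$, $(\frac32,-\frac12)$ and $(\frac{11}6,-\frac76,\frac13)$, with $\gamma=\frac12$, $\frac14$ and $\frac7{96}$.

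There are also formulas of any order $p$. Let $b(z)=\sum_{l=1}^p(1-z)^{l-1}/l$ be the polynomial of BDF$p$, and set
$$\sum_j\alpha_jz^j=1+(b(z)-1)\Big[1-\Big(1-\big(\tfrac{1+z}2\big)^N\Big)^p\Big].$$
This equals $b(z)+O((1-z)^p)$, so the formula has order $p$. The bracket is bounded by $C_p|\frac{1+z}2|^N$ for $|z|\le1$, and $b(1)=1$. Hence the polynomial tends to $1$ uniformly on the closed disc as $N\to\infty$, and (\ref{eqn:coef}) holds for large $N$.
\end{rmk}

Let $u^0=u^0_\eps\in\cK$ with $E(u^0)\le C$, and set $u^n=u^0$ for $n<0$. Equation (\ref{eqn:ms}) is the Euler-Lagrange equation of
$$J_n(v)=E(v)+\frac{\alpha_0\eps}{2\tau}\|v-\tilde u^n\|^2,\qquad\tilde u^n=u^{n-1}-\sum_{j=1}^k\frac{\alpha_j}{\alpha_0}(u^{n-j}-u^{n-j-1}).$$
A \emph{discrete solution with tolerance $\kappa\ge0$} is a sequence such that
\begin{equation}\label{eqn:scheme}
u^n\in\cK,\qquad J_n(u^n)\le\inf_{H^1}J_n+\kappa,\qquad n\ge1.
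\end{equation}
Except in Proposition \ref{prop:sharp}, we assume that
\begin{equation}\label{eqn:regime}
\eps^2/\tau\to0,\qquad\lambda=\tau/\eps\to0,\qquad\kappa/\tau\to0.
\end{equation}

\begin{rmk}\label{rmk:exist}
Let $\beta>0$ and $|\hat u|\le C$. The functional $E(v)+\frac{\beta\eps}{2\tau}\|v-\hat u\|^2$ has a minimizer in $H^1$ by the direct method. For $|z|\ge R$, the radial derivative of $W(z)+\frac{\beta\eps^2}{2\tau}|z-\hat u|^2$ is at least $c_0-C\eps^2/\tau$, which is positive for small $\eps$. Radial truncation then shows that every minimizer $v$ lies in $\cK$. It satisfies $w(v)=-\frac{\beta\eps}\tau(v-\hat u)$, and so belongs to $H^2\cap C^1$. In particular, discrete solutions with $\kappa=0$ exist.
\end{rmk}

\subsection{The basic stability estimate}
We first trade the tolerance for a small forcing term. Let $\beta=\alpha_0+\gamma$.

\begin{lem}\label{lem:red}
Given a discrete solution, there are $z^n\in\cK\cap H^2\cap C^1$, $n\ge1$, with $\sup_n\|z^n-u^n\|_\eps\to0$ and the following properties. Put $z^n=u^0$ for $n\le0$, $q^n=(z^n-z^{n-1})/\tau$ and $w^n=w(z^n)$. Then $\|w^n\|_{L^\infty}\le C\eps/\tau$, and for every $T$
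\begin{gather}
w^n=-\eps\cD q^n+\eps g^n,\qquad\sum_{0<t^n\le T}\tau\eps\|g^n\|^2\to0,\label{eqn:EL}\\
\int_\Omega\cB(v,z^n)+\frac{\beta\eps}{2\tau}\|v-z^n\|^2\ge0\qquad\forall\,v\in\cK.\label{eqn:min}
\end{gather}
\end{lem}
\begin{proof}
Let $z^n$ minimize $\tilde J_n(v)=J_n(v)+\frac{\gamma\eps}{2\tau}\|v-u^n\|^2$. Remark \ref{rmk:exist} gives its regularity and the bound on $w^n$. By (\ref{eqn:taylor}) and the Euler-Lagrange equation, the left side of (\ref{eqn:min}) equals $\tilde J_n(v)-\tilde J_n(z^n)$, which is nonnegative.

Let $r^n=z^n-u^n$. From $\tilde J_n(z^n)\le J_n(u^n)\le J_n(z^n)+\kappa$ we get $\eps\|r^n\|^2\le C\kappa\tau$. The Euler-Lagrange equation has the form (\ref{eqn:EL}), where $\tau g^n$ is a fixed linear combination of $r^n,\dots,r^{n-k-1}$. So the sum in (\ref{eqn:EL}) is at most $C\kappa/\tau$.

Moreover $\eps^{-1}\|r^n\|^2\le C\lambda^2\kappa/\tau$. For $v=u^n$ the left side of (\ref{eqn:min}) is at most $\kappa$, whence $\eps\|\nabla r^n\|^2\le2\kappa+C\eps^{-1}\|r^n\|^2\to0$.
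\end{proof}

For BDF2, the energy bound in the next lemma is that of Matthes and Plazotta \cite{MP}.

\begin{lem}\label{lem:stab}
With sums and maxima taken over $0<t^n\le T$,
\begin{gather}
\max E(z^n)+\sum\tau\big(\eps\|q^n\|^2+\eps^{-1}\|w^n\|^2\big)\le C,\label{eqn:stab1}\\
\max\eps\|\nabla^2z^n\|^2\le C\eps^{-2},\qquad\sum\tau\|z^n-z^{n-1}\|_\eps^2\le C\lambda^2.\label{eqn:stab2}
\end{gather}
\end{lem}
\begin{proof}
Taking $v=z^{n-1}$ in (\ref{eqn:min}) and using (\ref{eqn:taylor}) and (\ref{eqn:EL}), we find
\begin{equation}\label{eqn:step}
E(z^n)-E(z^{n-1})+\tau\eps\Big((\cD q^n,q^n)-\frac\beta2\|q^n\|^2\Big)\le\tau\eps(g^n,q^n).
\end{equation}
By (\ref{eqn:pos}), the quadratic terms sum to at least $\frac\gamma2\sum\tau\eps\|q^n\|^2$. Young's inequality and (\ref{eqn:EL}) now give (\ref{eqn:stab1}). Next,
$$\eps\|\Delta z^n\|^2\le2\eps^{-1}\|w^n\|^2+2\eps^{-3}\|W'(z^n)\|^2\le C\tau^{-1}+C\eps^{-2}\le C\eps^{-2}.$$
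For $n\ge2$ we test $w^n-w^{n-1}$ with $z^n-z^{n-1}$ and obtain
$$\|z^n-z^{n-1}\|_\eps^2\le C\lambda^2\eps\|q^n\|^2+\tau(\|w^n\|+\|w^{n-1}\|)\|q^n\|.$$
For $n=1$ the left side is at most $C+\lambda^2\eps\|q^1\|^2$. Multiplying by $\tau$ and summing gives the bound $C(\lambda^2+\tau)$, and $\tau\le\lambda^2$ for small $\eps$.
\end{proof}

Since $|W'|^2\le CW$, we have for $v,v'\in\cK$
$$\|e(v)-e(v')\|_{L^1}\le C\|v-v'\|_\eps\big(E(v)^{1/2}+\|v-v'\|_\eps\big).$$
Thus $z^n$ and $u^n$ have the same limits, and so do their energy densities. \emph{Until the end of Section 5.2 we write $u^n$ for $z^n$.}

\subsection{The localized estimate}
\begin{lem}\label{lem:loc}
For all $n\ge1$, $v\in\cK$ and smooth $\eta\ge0$ on $\Omega$,
\begin{align}
E_\eta(u^n)\le{}&E_\eta(v)-(w^n,\eta(v-u^n))+\eps(v-u^n,\partial_{\nabla\eta}u^n)\label{eqn:loc}\\
&+\frac{\beta\eps}{2\tau}\int_\Omega\eta|v-u^n|^2+C\eps\|\nabla\eta\|_{L^\infty}\|v-u^n\|_\eps^2.\nonumber
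\end{align}
\end{lem}
\begin{proof}
Let $b(v)=\cB(v,u^n)+\frac{\beta\eps}{2\tau}|v-u^n|^2$ and $\ell=\eps\|\nabla\eta\|_{L^\infty}$. By (\ref{eqn:min}) we may assume $\ell>0$. For $s>0$ put
$$\zeta_s=\min\{1,(\eta-s)_+/\ell\},\qquad v_s=u^n+\zeta_s(v-u^n)\in\cK.$$
Then $b(v_s)=0$ where $\eta\le s$, and $b(v_s)=b(v)$ where $\eta\ge s+\ell$. Since $|\nabla\zeta_s|\le1/\eps$ and $\eps/\tau\le1/\eps$, both $|b(v_s)|$ and $|b(v)|$ are bounded by $CG$, where $G=\eps|\nabla(v-u^n)|^2+\eps^{-1}|v-u^n|^2$. So (\ref{eqn:min}), applied to $v_s$, yields
$$0\le\int_{\{\eta>s\}}b(v)+C\int_{\{s<\eta<s+\ell\}}G.$$
Integration over $s>0$ gives $\int\eta\,b(v)\ge-C\ell\|v-u^n\|_\eps^2$. By (\ref{eqn:taylor}), this is (\ref{eqn:loc}).
\end{proof}

\section{Equipartition and structure of the interface at fixed times}
We call a sequence $u=u_\eps\in\cK\cap H^2\cap C^1$, with $w=w(u)$, \emph{admissible} if $E(u)\le C$ and there are positive numbers $\omega=\omega_\eps\to0$ such that
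\begin{equation}\label{eqn:adm}
\eps\|w\|^2+\eps\|w\|_{L^\infty}\le\omega,\qquad\int_\Omega\cB(v,u)+\frac\omega\eps\|v-u\|^2\ge0\quad\forall\,v\in\cK.
\end{equation}
By Lemmas \ref{lem:red} and \ref{lem:stab}, any choice of iterates $u^{n(\eps)}$ with $0<t^{n(\eps)}\le T$ is admissible, with $\omega=C\eps^2/\tau$. If $v\in\cK$ agrees with $u$ outside a set $U$, then (\ref{eqn:adm}) and (\ref{eqn:taylor}) give
\begin{equation}\label{eqn:am}
E(u;U)\le E(v;U)+\int_U\Big(|w||v-u|+\frac\omega\eps|v-u|^2\Big).
\end{equation}

\subsection{Equipartition of the energy}
Let $Q'\subset Q''$ be concentric cubes whose boundaries are at distance $\ell\ge\eps$. Let $v\in H^1(Q'')$ with $|v|\le R$. We claim that
\begin{align}
E(u;Q')\le{}&E(v;Q'')+\frac{C\eps}\ell\int_{Q''}\Big(e(u)+e(v)+\frac{|v-u|^2}\eps\Big)\label{eqn:glue}\\
&+\int_{Q''}\Big(|w||v-u|+\frac\omega\eps|v-u|^2\Big).\nonumber
\end{align}
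This is De Giorgi's slicing argument. Among $\lfloor\ell/\eps\rfloor$ disjoint shells of width $\eps$ in $Q''\setminus Q'$, choose the one on which $e(u)+e(v)+|v-u|^2/\eps$ has the least integral. Use in (\ref{eqn:am}) the function equal to $v$ inside the shell and to $u$ outside, interpolated linearly across it. On the shell, its energy density is at most $C(e(u)+e(v)+|v-u|^2/\eps)$, and (\ref{eqn:glue}) follows.

\begin{prop}\label{prop:equi}
For every admissible sequence, $\int_\Omega|\xi(u)|\to0$.
\end{prop}
\begin{proof}
Let $D=e(u)-\sqrt{2W(u)}\,|\nabla u|\ge0$. Since $|\xi(u)|^2\le2e(u)D$, it suffices to show that $\int_\Omega D\to0$. Fix large numbers $K$ and $L$. Tile $\Omega$ by cubes $Q$ of side $\ell\in[L\eps,2L\eps]$, and write $E_Q=E(u;3Q)$, so that $\sum_QE_Q\le C$.

{\it Step 1: Cubes with $\ell^{1-d}E_Q\notin[1/K,K]$.} We claim that for some well $a$
\begin{equation}\label{eqn:well}
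\eps^{-1}\int_{3Q}|u-a|^2\le C\big(1+LK^{-1/(d-1)}\big)E_Q.
\end{equation}
If $E_Q>K\ell^{d-1}$, any well will do, since the left side is at most $CL\ell^{d-1}$.

If $E_Q<\ell^{d-1}/K$, the part of $3Q$ where $\dist(u,\cA)>\delta_0$ has measure at most $C\eps E_Q\le C\ell^d/L$. So, for $L$ large, some $\psi_i(u)$ equals $1$ on at least a fraction $1/(2P)$ of $3Q$. The Sobolev-Poincar\'e inequality for $1-\psi_i(u)$ gives
$$|3Q\cap\{\psi_i(u)=0\}|\le CE_Q^{d/(d-1)}\le C\ell K^{-1/(d-1)}E_Q.$$
Elsewhere $|u-a_i|^2\le CW(u)$, and (\ref{eqn:well}) follows.

Now apply (\ref{eqn:glue}) to $Q\subset3Q$ with $v=a$, and use $|w||u-a|\le L\eps|w|^2+|u-a|^2/(L\eps)$. Once $\omega\le1/L$, we obtain
$$E(u;Q)\le C\big(L^{-1}+K^{-1/(d-1)}\big)E_Q+L\eps\int_{3Q}|w|^2.$$
These cubes therefore carry energy at most $C(L^{-1}+K^{-1/(d-1)})+CL\omega$.

{\it Step 2: The remaining cubes.} Their number is at most $CK\ell^{1-d}$. At most $C\omega^{1/2}\ell^{1-d}$ of them satisfy $\eps\int_{3Q}|w|^2>\omega^{1/2}\ell^{d-1}$, and these carry energy at most $CK\omega^{1/2}$. We claim that all the others satisfy
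\begin{equation}\label{eqn:good}
\int_QD\le K^{-2}\ell^{d-1},
\end{equation}
provided that $L\ge L_0(K)$ and that $\eps$ is small depending on $K$ and $L$.

If not, (\ref{eqn:good}) fails along a sequence with $L\to\infty$ and $L\omega^{1/2}\to0$. Rescale $Q$ to the unit cube. The new parameter $\eps/\ell$ tends to zero, and the energy on $3Q$ is at most $K$. The last integral in (\ref{eqn:glue}) becomes at most $C(L\omega^{1/2})^{1/2}+CL\omega$, which tends to zero.

By Theorem \ref{thm:baldo}, the rescaled maps converge in $L^1(3Q)$ to a partition $u_*$. Use its recovery sequence as $v$ in (\ref{eqn:glue}), with fixed open cubes $Q\Subset Q'\Subset Q''\Subset3Q$. As $\|v-u\|_{L^2(3Q)}\to0$, we get $\limsup E(u;Q')\le F_{u_*}(\overline{Q''})$. Choose $Q'$ with $F_{u_*}(\partial Q')=0$ and let $Q''$ shrink to $Q'$. Then
$$\limsup E(u;Q')\le F_{u_*}(Q')\le\liminf\int_{Q'}\sqrt{2W(u)}\,|\nabla u|.$$
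So $\int_QD\to0$ in the rescaled variables, a contradiction.

Altogether, $\limsup\int_\Omega D\le C(L^{-1}+K^{-1/(d-1)}+K^{-1})$. Let $L\to\infty$ and then $K\to\infty$.
\end{proof}

Let $\Sigma_\delta=\{x:\dist(u(x),\cA)\ge\delta\}$. As in the scalar case \cite{HT}, little energy lies outside this set.

\begin{lem}\label{lem:near}
For every admissible sequence, $0<\delta\le\delta_0$ and smooth $\phi\ge0$,
$$\int_{\Omega\setminus\Sigma_\delta}\phi\,e(u)\le C\delta\int_{\Sigma_\delta}\phi\,\eps|\nabla u|^2+o(1),$$
where $C$ is independent of $\delta$ and $\phi$.
\end{lem}
\begin{proof}
Let $G(z)=\sum_i\psi_i(z)\min\{1,\delta/|z-a_i|\}(z-a_i)$. Then $G\cdot W'\ge0$ and $\|G(u)\|^2\le C\eps$. The projection onto a ball is a monotone map. Hence $\nabla G(u):\nabla u$ equals $|\nabla u|^2$ outside $\Sigma_\delta$, and is at least $-C\delta|\nabla u|^2$ on $\Sigma_\delta$. Testing $w$ with $\phi G(u)$ gives
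$$\int_\Omega\phi\,\eps\nabla G(u):\nabla u\le(w,\phi G(u))-\eps(G(u),\partial_{\nabla\phi}u)=O(\omega^{1/2}+\eps).$$
It remains to use $e=\eps|\nabla u|^2-\xi$ and Proposition \ref{prop:equi}.
\end{proof}

\subsection{The lower density bound using duality}
We need a convex function with small gradient and bounded Hessian, whose Laplacian is bounded below on a prescribed small set.

\begin{lem}\label{lem:dual}
Let $Z\subset\R^N$ be compact. There is a convex $f\in C^{1,1}(\R^N)$ with
$$0\le\nabla^2f\le I,\qquad|\nabla f|\le C_N|Z|^{1/N},\qquad\Delta f\ge\tfrac12\ \mbox{ a.e.\ on }Z.$$
\end{lem}
\begin{proof}
We may assume $|Z|>0$. Choose $\zeta\in C_c(\R^N)$ with $1_Z\le\zeta\le1$ and $\int\zeta\le2|Z|$. Let $B$ be the closed ball about $0$ of volume $3|Z|$. Let $\mathcal C$ be the set of convex functions $\varphi$ on $\R^N$ with $\varphi(0)=0$ and $\nabla\varphi\in B$ a.e. This set is convex, and compact for locally uniform convergence.

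{\it Step 1: The auxiliary problem.} For $\varphi\in\mathcal C$ the map $\Pi=(\mathrm{id}+\partial\varphi)^{-1}$ is defined everywhere and is $1$-Lipschitz. Up to a null set, $\{y:\zeta(y+\nabla\varphi(y))>s\}\subset\Pi(\{\zeta>s\})$. Hence $\int\zeta(y+\nabla\varphi(y))\,dy\le2|Z|$, and there is $c_\varphi>0$ such that
$$\rho_\varphi(y)=\zeta(y+\nabla\varphi(y))+c_\varphi e^{-|y|^2}$$
has integral $|B|$. Since $\rho_\varphi>0$, Brenier's theorem \cite[Theorem 2.12]{Vi1} gives a unique $\mathcal T\varphi\in\mathcal C$ whose gradient pushes $\rho_\varphi\,dy$ forward to $1_B\,dy$.

If $\varphi_j\to\varphi$ in $\mathcal C$, the gradients converge a.e., and so $\rho_{\varphi_j}\to\rho_\varphi$ in $L^1$. The gradient of any limit point of $\mathcal T\varphi_j$ then pushes $\rho_\varphi$ to $1_B$. By uniqueness, $\mathcal T$ is continuous. The Schauder-Tychonoff theorem gives a fixed point $\varphi$.

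By the theorems of Alexandrov \cite[Theorem 14.25]{Vi2} and McCann \cite[Theorem 4.8]{Vi1}, there is a null set $Y$ outside which $\partial\varphi$ is differentiable and
\begin{equation}\label{eqn:MA}
\det\nabla^2\varphi(y)=\rho_\varphi(y)\ge\zeta(y+\nabla\varphi(y)).
\end{equation}

{\it Step 2: Regularization.} Let $f(x)=\min_y\{\varphi(y)+\frac12|x-y|^2\}$ be the Moreau envelope of $\varphi$. It satisfies $0\le\nabla^2f\le I$ and
$$\nabla f(x)=x-\Pi(x)\in\partial\varphi(\Pi(x))\subset B.$$
By the area formula, $\det\nabla\Pi=0$ a.e.\ on $\Pi^{-1}(Y)$. At such points $\nabla^2f=I-\nabla\Pi$ has the eigenvalue $1$.

If $x\in Z$ and $y=\Pi(x)\notin Y$, then $x=y+\nabla\varphi(y)$. By (\ref{eqn:MA}), $\nabla^2\varphi(y)$ has an eigenvalue at least $1$. Thus $\nabla^2f(x)=I-(I+\nabla^2\varphi(y))^{-1}$ has an eigenvalue at least $\frac12$.
\end{proof}

\begin{prop}\label{prop:rect}
Let $u$ be admissible, and suppose that $e(u)\,dx\rightharpoonup\mu$ and $|w||\nabla u|\,dx\rightharpoonup\varrho$ as finite measures. Then $\mu=\theta\cH^{d-1}\llcorner\Gamma$ is rectifiable, and $\eps\nabla u^T\nabla u\,dx\rightharpoonup\nu\otimes\nu\,\mu$.
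\end{prop}
\begin{proof}
Let $Q_r$ be the closed cube of side $r<1$ about a point $x_0$. Let $\Sigma=\Sigma_{\delta_0}\cap Q_r$, let $\pi_i$ delete the $i$-th coordinate, and put $Z_i=\pi_i(\Sigma)$.

Consider a segment which crosses $Q_r$ in the $i$-th direction and meets $\Sigma$. Along it, $\dist(u,\cA)$ either stays above $\delta_0/2$ or passes from $\delta_0/2$ to $\delta_0$. In both cases the segment carries energy at least $c>0$, if $\eps\le r$. Hence $|Z_i|\le CE(u;Q_r)$.

Let $f_i$ be given by Lemma \ref{lem:dual} for $Z_i\subset\R^{d-1}$, and let $f=\sum_if_i\circ\pi_i$. Then
$$0\le\nabla^2f\le dI,\qquad|\nabla f|\le CE(u;Q_r)^{1/(d-1)}.$$
Given a unit vector $p$, choose $i$ with $p_i^2\ge1/d$. Every summand of $f$ contributes a nonnegative amount to $\Delta f-\nabla^2f\,p\cdot p$. The $i$-th one contributes at least $(1-|\pi_ip|^2)\Delta f_i$, which is at least $1/(2d)$ a.e.\ on $\Sigma$. We apply this to the direction of the gradient of each component of $u$. Since $S(u)=\eps(|\nabla u|^2I-\nabla u^T\nabla u)-\xi I$, we obtain
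$$S(u):\nabla^2f\ge\frac\eps{2d}|\nabla u|^2\,1_\Sigma-d^2|\xi|\qquad\mbox{a.e.\ in }Q_r.$$

Let $\phi$ be a cutoff between $Q_{r/2}$ and $Q_r$, and take $X=\phi\nabla f$ in (\ref{eqn:stress}). This gives
$$\int_\Sigma\phi\,\eps|\nabla u|^2\le C\int_\Omega|\xi|+CE(u;Q_r)^{1/(d-1)}\Big(\frac{E(u;Q_r)}r+\int_{Q_r}|w||\nabla u|\Big).$$
By Proposition \ref{prop:equi} and Lemma \ref{lem:near}, the limit $\eps\to0$ yields
\begin{equation}\label{eqn:ball}
\mu(Q_{r/2})\le C\big(r^{1-d}\mu(Q_r)\big)^{1/(d-1)}\big(\mu(Q_r)+r\varrho(Q_r)\big),
\end{equation}
with $C$ independent of $r$ and $x_0$.

For $\mu$-a.e.\ $x_0$, the ratios $\varrho(Q_r)/\mu(Q_r)$ and $r^d/\mu(Q_r)$ stay bounded as $r\to0$, by Besicovitch's differentiation theorem. The second bound forces $\mu(Q_{r/2})\ge2^{-d-1}\mu(Q_r)$ along some sequence $r\to0$. Along that sequence, (\ref{eqn:ball}) gives $r^{1-d}\mu(Q_r)\ge c>0$.

By Proposition \ref{prop:equi}, any limit of $\eps\nabla u^T\nabla u\,dx$ has the form $M\mu$ with $M\ge0$ and $\tr M=1$. By (\ref{eqn:stress}), $|\int(I-M):\nabla X\,d\mu|\le\int|X|\,d\varrho$. Theorem \ref{thm:allard} completes the proof.
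\end{proof}

\subsection{Quantization of the density}
We follow the strategy of Hutchinson and Tonegawa \cite{HT}, and count transitions along a well chosen line. Step 1 is the argument of Allard's strong constancy lemma \cite{Al2}.

\begin{prop}\label{prop:quant}
In Proposition \ref{prop:rect}, $\theta\in\cS$ holds $\mu$-a.e.
\end{prop}
\begin{proof}
Almost every $x_0$ has the following properties: $\mu$ has an approximate tangent plane at $x_0$ with multiplicity $\theta=\theta(x_0)$, $x_0$ is a Lebesgue point of $\nu\otimes\nu$, and $\varrho(B_r(x_0))=O(r^{d-1})$. Choose coordinates $x=(x',x_d)$ in which the plane is $\{x_d=0\}$. Primes refer to the first $d-1$ variables.

Fix $\delta\in(0,\delta_0]$. Replace $u$ by $u(x_0+r\,\cdot)$ and $\eps$ by $\eps/r$, where $r\to0$ slowly enough. On $U=B_2'\times(-2,2)$, Proposition \ref{prop:rect} and Lemma \ref{lem:near} give
\begin{gather*}
e(u)\,dx\rightharpoonup\theta\cH^{d-1}\llcorner\{x_d=0\},\qquad\limsup\int_{U\setminus\Sigma_\delta}e(u)\le C\theta\delta,\\
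\int_U\big(\eps|\nabla'u|^2+|w||\nabla u|+e(u)1_{\{|x_d|>1/2\}}\big)\to0.
\end{gather*}

{\it Step 1: Most lines carry energy close to $\theta$.} Let $\zeta\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$, and let $\bar e(x')=\int\zeta(x_d)e(u)\,dx_d$. Integrating the first $d-1$ components of $\dv S(u)=w\cdot\nabla u$ against $\zeta$, we find
$$\nabla'\bar e=\dv'A+b,\qquad A=\int\zeta\,\eps\nabla'u^T\nabla'u\,dx_d,$$
where $A$ and $b$ tend to zero in $L^1(B_2')$.

Let $\phi$ be a cutoff between $B_1'$ and $B_2'$, and let $\mathcal N$ be the gradient of the Newtonian kernel of $\R^{d-1}$. Then $\phi\bar e=\mathcal N*\dv'(\phi A)+\mathcal N*\tilde b$, with $\tilde b$ bounded in $L^1$ and supported in $B_2'$. The second term is precompact in $L^1_{\rm loc}$. The first tends to zero as a distribution, and also in measure by the weak $L^1$ estimate of Calder\'on and Zygmund. Since $\bar e\rightharpoonup\theta$, it follows that $\bar e\to\theta$ in measure on $B_1'$.

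{\it Step 2: Choice of a line.} The function
$$G(x')=\int_{-2}^2\big(\eps|\nabla'u|^2+e(u)1_{\{|x_d|>1/2\}}\big)\,dx_d,\qquad x'\in B_2',$$
tends to zero in $L^1$. Hence $G$ and its Hardy-Littlewood maximal function $G^*$ tend to zero in measure. By Chebyshev's inequality we can choose $x'=x'_\eps\in B_1'$ with
$$\bar e(x')\to\theta,\qquad G(x')+G^*(x')\to0,\qquad\int_{-2}^2\big(e(u)1_{U\setminus\Sigma_\delta}\big)(x',x_d)\,dx_d\le C\theta\delta.$$

On this line, each point of $\Sigma_\delta$ with $|x_d|\le1$ has energy at least $c(\delta)>0$ within distance $\eps$. So, along a subsequence, there are a fixed number of heights $s_1,\dots,s_N$ with $|s_l-s_{l'}|/\eps\to\infty$ for $l\ne l'$, such that all these points lie within $O(\eps)$ of some $s_l$.

{\it Step 3: The transitions.} Since $\eps\|w\|_{L^\infty}\to0$, elliptic estimates show that a subsequence of $y\mapsto u((x',s_l)+\eps y)$ converges in $C^1_{\rm loc}(\R^d)$ to a map $V_l$. Since $G^*(x')\to0$, $V_l$ depends only on $y_d$. Its energy $E_l=\int_\R(\frac12|V_l'|^2+W(V_l))$ is at most $\theta$. Therefore $V_l$ tends to wells $a_i$ and $a_j$ at $\mp\infty$, and $E_l\ge\sigma_{ij}$, where $\sigma_{ii}=0$.

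Passing to the limit in (\ref{eqn:am}), we see that $V_l$ minimizes the energy in $\R^d$ under compactly supported perturbations bounded by $R$. By reparametrization, $\sigma_{ij}$ is the infimum of the one-dimensional energy among curves from $a_i$ to $a_j$. If $E_l>\sigma_{ij}$, we could thus lower $E_l$ by changing $V_l$ on a bounded interval. Making this change over a ball $B'_\rho$ gains $c\rho^{d-1}$, while interpolating back to $V_l$ near the lateral boundary costs $O(\rho^{d-2})$. This is impossible for large $\rho$. Hence $E_l=\sigma_{ij}$.

By Step 2, $\sum_lE_l\le\theta\le\sum_lE_l+C\theta\delta$. Since $\delta$ is arbitrary and $\cS$ is closed, $\theta\in\cS$.
\end{proof}

\section{Convergence}
\subsection{Preliminary limits}
Let $u_\eps(t)=u^n$ and $w_\eps(t)=w^n$ for $t\in(t^{n-1},t^n]$. Let $u_\eps(0)=u^0$ and $\mu_t^\eps=e(u_\eps(t))\,dx$.

\begin{lem}\label{lem:meas}
There are a subsequence and measures $\mu_t$, weakly left continuous for $t>0$, such that $\mu_t^\eps\rightharpoonup\mu_t$ for $t=0$ and for all but countably many $t>0$. They satisfy part (1) of Definition \ref{defn:flow}, and on $\Omega\times[0,\infty)$
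\begin{equation}\label{eqn:lim}
\eps\nabla u_\eps^T\nabla u_\eps\,dx\,dt\rightharpoonup\nu\otimes\nu\,\mu,\qquad w_\eps\cdot\nabla u_\eps\,dx\,dt\rightharpoonup H\mu.
\end{equation}
\end{lem}
\begin{proof}
For smooth $\eta\ge0$ on $\Omega$, (\ref{eqn:loc}) with $v=u^{n-1}$ gives
$$E_\eta(u^n)-E_\eta(u^{n-1})\le C\tau\big(1+\eps\|q^n\|^2+\eps^{-1}\|w^n\|^2\big)+C\eps\|u^n-u^{n-1}\|_\eps^2.$$
By Lemma \ref{lem:stab}, the right sides have a bounded sum over $t^n\le T$. So the functions $t\mapsto\int\eta\,d\mu_t^\eps$ have uniformly bounded variation on $[0,T]$. Helly's theorem, applied to a countable dense family of $\eta$, gives a limit measure for every $t$. This limit is weakly continuous outside a countable set of times. For $t>0$ we let $\mu_t$ be its limit from the left.

By (\ref{eqn:stab1}) and Fatou's lemma, $\liminf\eps^{-1}\|w_\eps(t)\|^2<\infty$ for a.e.\ $t$. For such $t$, $\int|w_\eps(t)||\nabla u_\eps(t)|$ is bounded along a subsequence depending on $t$. Propositions \ref{prop:rect} and \ref{prop:quant} show that, for a.e.\ $t$, $\mu_t$ is rectifiable with density in $\cS$.

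Along a further subsequence both measures in (\ref{eqn:lim}) converge. By Proposition \ref{prop:equi}, the first limit is $M\mu$ with $M\ge0$ and $\tr M=1$. For continuous $X$ vanishing for $t\ge T$, (\ref{eqn:stab1}) gives
$$\Big|\int_0^T(w_\eps,\partial_Xu_\eps)\,dt\Big|^2\le C\int_0^T\eps\|\partial_Xu_\eps\|^2\,dt,$$
with $C$ independent of $X$. So the second limit is $H\mu$ with $H\in L^2_{\rm loc}(\mu)$, and
\begin{equation}\label{eqn:perp}
\Big|\int H\cdot X\,d\mu\Big|^2\le C\int MX\cdot X\,d\mu.
\end{equation}
From (\ref{eqn:stress}) we obtain $\int(I-M):\nabla X\,d\mu_t=-\int H\cdot X\,d\mu_t$ for a.e.\ $t$ and all $X\in C^1(\Omega)$. By Theorem \ref{thm:allard}, $M=\nu\otimes\nu$, and so $H$ is the mean curvature. Finally, (\ref{eqn:perp}) extends to $X\in L^2(\mu)$, which shows that $H$ is normal.
\end{proof}

\begin{lem}\label{lem:phase}
Along a further subsequence, $u_\eps(t)\to u(t)=\sum a_i\chi_i(t)$ in $L^1(\Omega)$, locally uniformly in $t\ge0$. Moreover $u\in C^{1/2}_{\rm loc}([0,\infty);L^1)$ and $F_{u(t)}\le\mu_t$. The space-time gradient of each $\chi_i$ is a measure, absolutely continuous with respect to $\mu$.
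\end{lem}
\begin{proof}
We have $|\psi_i(z)-\psi_i(z')|\le C(\sqrt{W(z)}+|z-z'|)|z-z'|$. By (\ref{eqn:stab1}), $\sum\|u^n-u^{n-1}\|^2\le C\lambda$. Hence, for bounded weights $\phi^n\ge0$ and sums over $0<t^n\le T$,
\begin{equation}\label{eqn:time}
\sum\int_\Omega\phi^n|\psi_i(u^n)-\psi_i(u^{n-1})|\le C\Big(\sum\tau\int_\Omega(\phi^n)^2e(u^n)\Big)^{1/2}+C\lambda\sup|\phi^n|.
\end{equation}
In particular,
$$\|\psi_i(u_\eps(t))-\psi_i(u_\eps(s))\|_{L^1}\le C(|t-s|+\tau)^{1/2}+C\lambda.$$
The functions $\psi_i(u_\eps(t))$ are also bounded in $BV(\Omega)$. The Arzel\`a-Ascoli argument gives locally uniform limits $\chi_i\in C^{1/2}_{\rm loc}([0,\infty);L^1)$. Since $\int W(u_\eps(t))\le C\eps$, the $\chi_i(t)$ define a partition and $u_\eps\to\sum a_i\chi_i$.

Theorem \ref{thm:baldo} gives $F_{u(t)}\le\mu_t$ whenever $\mu_t^\eps\rightharpoonup\mu_t$. The remaining times follow from left continuity and lower semicontinuity. Finally $|\nabla\chi_i|\le C\mu$, and (\ref{eqn:time}) gives $|\int\chi_i\phi_t|\le C\|\phi\|_{L^2(\mu)}$ for $\phi\in C_c^1(\Omega\times(0,T))$.
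\end{proof}

\subsection{Convergence to multiphase Brakke flow}
\begin{thm}\label{thm:main}
Let $d\ge2$, let $W$ be as in Section 2.1, and let the coefficients satisfy (\ref{eqn:coef}). Let $u^0_\eps\in\cK$ have bounded energy, and let $(u^n)$ be discrete solutions (\ref{eqn:scheme}) with
$$\eps^2/\tau\to0,\qquad\tau/\eps\to0,\qquad\kappa/\tau\to0.$$
Then there are a subsequence and a multiphase Brakke flow $(u,\mu)$, in the sense of Definition \ref{defn:flow}, such that
\begin{enumerate}
\item $u_\eps(t)\to u(t)$ in $L^1(\Omega)$, locally uniformly in $t\in[0,\infty)$;
\item $e(u_\eps(t))\,dx\rightharpoonup\mu_t$ for $t=0$ and for all but countably many $t>0$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemmas \ref{lem:meas} and \ref{lem:phase}, it remains to prove (\ref{eqn:brakke}) and the transport equation. Fix $\eta\in C_c^\infty(\Omega\times[0,\infty))$ with $\eta\ge0$, and $X\in C_c^\infty(\Omega\times(0,\infty);\R^d)$. Choose $T$ so that both vanish for $t\ge T-1$. Write $\eta^n=\eta(\cdot,t^n)$ and $X^n=X(\cdot,t^n)$. For sequences of functions we use the inner product
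$$\langle a,b\rangle=\sum_{0<t^n\le T}\tau\eps\,(a^n,b^n).$$
The terms \emph{bounded} and $o(1)$, applied to sequences, refer to its norm. By (\ref{eqn:EL}) and (\ref{eqn:stab1}), $q$ is bounded and $w/\eps=-\cD q+o(1)$.

{\it Step 1: The velocity is the mean curvature.} Let $Y$ be a smooth field vanishing for $t\ge T-1$, and let $\partial_Yu$ denote the sequence $\partial_{Y^n}u^n$. It is bounded. By (\ref{eqn:stab2}), a forward shift of its index changes it by $o(1)$. Since $\sum\alpha_j=1$, shifting indices and using (\ref{eqn:lim}) we get
\begin{equation}\label{eqn:vel}
\langle q,\partial_Yu\rangle=\langle\cD q,\partial_Yu\rangle+o(1)=-\int H\cdot Y\,d\mu+o(1).
\end{equation}

{\it Step 2: The competitor.} Put $y=\partial_Xu$, $b=\partial_{\nabla\eta}u$ and $p=q+y$, with $y^n=0$ for $n\le0$. Let
$$v^n(x)=u^{n-1}(x-\tau X^n(x)).$$
Then $v^n\in\cK$. For small $\tau$ we have $X^1=0$, so no further regularity of $u^0$ is needed. For $n\ge2$, Taylor's formula gives
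\begin{gather*}
\|v^n-u^{n-1}\|\le C\tau\|\nabla u^{n-1}\|,\qquad\|\nabla(v^n-u^{n-1})\|\le C\tau\|\nabla u^{n-1}\|_{H^1},\\
\|v^n-u^{n-1}+\tau\partial_{X^n}u^{n-1}\|\le C\tau^2\|\nabla^2u^{n-1}\|.
\end{gather*}
With Lemma \ref{lem:stab}, these imply $\|v^n-u^{n-1}\|_\eps\le C\lambda$ and
\begin{equation}\label{eqn:comp}
\frac{v-u}\tau=-p+o(1),\qquad\sum\eps\|v^n-u^n\|_\eps^2\le C\frac{\eps\lambda^2}\tau=C\lambda.
\end{equation}

A change of variables shows that $s\mapsto E_{\eta^n}(u^{n-1}(\cdot-sX^n))$ is smooth near $s=0$, with second derivative bounded by $CE(u^{n-1})$. By (\ref{eqn:taylor}), its derivative at $s=0$ is
$$-(w^{n-1},\eta^n\partial_{X^n}u^{n-1})+\eps(\partial_{X^n}u^{n-1},\partial_{\nabla\eta^n}u^{n-1}).$$
Summing over $n$ and shifting the index,
$$\sum\big(E_{\eta^n}(v^n)-E_{\eta^n}(u^{n-1})\big)=-\langle w/\eps,\eta y\rangle+\langle y,b\rangle+o(1).$$
Now apply (\ref{eqn:loc}) with $\eta^n$ and $v^n$, sum, and use (\ref{eqn:comp}). Since $p-y=q$, we arrive at
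\begin{equation}\label{eqn:sum}
I_\eps:=\sum\big(E_{\eta^n}(u^n)-E_{\eta^n}(u^{n-1})\big)\le-\langle\cD q,\eta q\rangle+\frac\beta2\langle p,\eta p\rangle-\langle q,b\rangle+o(1).
\end{equation}

{\it Step 3: Brakke's inequality.} Apply (\ref{eqn:pos}) to the sequence $\sqrt{\eta^n}\,p^n$. As $\sqrt\eta$ is uniformly continuous and $p$ is bounded,
$$\frac\beta2\langle p,\eta p\rangle\le\langle\cD p,\eta p\rangle+o(1).$$
By (\ref{eqn:stab2}), $\cD y=y+o(1)$. By (\ref{eqn:vel}) with $Y=\eta X$, $\langle\cD q,\eta y\rangle=\langle q,\eta y\rangle+o(1)$. Therefore
$$\langle\cD p,\eta p\rangle=\langle\cD q,\eta q\rangle+2\langle q,\eta y\rangle+\langle y,\eta y\rangle+o(1).$$
The terms quadratic in $q$ cancel in (\ref{eqn:sum}), which becomes
$$I_\eps\le2\langle q,\eta y\rangle+\langle y,\eta y\rangle-\langle q,b\rangle+o(1).$$
Summation by parts shows that $I_\eps\to-\int\eta(\cdot,0)\,d\mu_0-\int\eta_t\,d\mu$. Using (\ref{eqn:lim}) and (\ref{eqn:vel}) on the right, we conclude that
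$$-\int\eta(\cdot,0)\,d\mu_0\le\int\big(\eta_t+H\cdot\nabla\eta+\eta(|X|^2-2H\cdot X)\big)\,d\mu.$$
Letting $X\to H$ in $L^2(\eta\mu)$ gives
\begin{equation}\label{eqn:dist}
-\int\eta(\cdot,0)\,d\mu_0\le\int\big(\eta_t+H\cdot\nabla\eta-\eta|H|^2\big)\,d\mu.
\end{equation}
Multiply $\eta$ by a cutoff in time which rises on $(t_1-s,t_1)$ and falls on $(t_2-s,t_2)$, omitting the rise if $t_1=0$. As $s\to0$, the left continuity of $\mu_t$ gives (\ref{eqn:brakke}).

{\it Step 4: Transport of the phases.} We argue in space-time, in the spirit of \cite{MR,ST,Ta}. By (\ref{eqn:dist}), the distribution $\partial_t\mu+\dv(H\mu)+|H|^2\mu$ is nonpositive. So the space-time divergence $\mathfrak m$ of $(H,1)\mu$ is a Radon measure on $\Omega\times(0,\infty)$.

Let $\Lambda$ be the reduced boundary of $\{\chi_i=1\}$ in space-time, and let $\varsigma=\cH^d\llcorner\Lambda$. Write $\mu=\vartheta\varsigma+\mu^s$ with $\mu^s\perp\varsigma$. By Lemma \ref{lem:phase}, $\varsigma\ll\mu$, so $\vartheta>0$ holds $\varsigma$-a.e.

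By differentiation of measures, $\varsigma$-a.e.\ point $z$ has two properties. First, the rescalings of $(H,1)\mu$ about $z$, normalized by $r^{-d}$, converge to
$$\vartheta(z)\,(H(z),1)\,\cH^d\llcorner T_z\Lambda.$$
Second, $|\mathfrak m|(B_r(z))=O(r^d)$. By the second property, the divergences of the rescalings have mass $O(r)$ on bounded sets. The limit is therefore divergence free, which means that $(H(z),1)$ is tangent to $\Lambda$. This is the identity $\partial_t\chi_i+H\cdot\nabla\chi_i=0$.
\end{proof}

\begin{rmk}
Any partition $u_0$ can serve as initial datum. For its recovery sequence, Theorem \ref{thm:main} gives a flow with $u(0)=u_0$ and $\mu_0=F_{u_0}$. Part (3) of Definition \ref{defn:flow} prevents this flow from vanishing suddenly while at least two phases have positive volume.
\end{rmk}

\subsection{Finite elements and sharpness of the step restriction}
Let $U_h$ be the space of continuous piecewise linear maps on a shape regular periodic triangulation of mesh size $h$. Membership of $U_h\cap\cK$ only requires the nodal values to be bounded by $R$.

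\begin{prop}\label{prop:fe}
Let $u^0\in U_h\cap\cK$ have bounded energy, and let $u^n$ minimize $J_n$ over $U_h\cap\cK$. If $\eps^2\ll\tau\ll\eps$ and $h^2=o(\tau\eps^2)$, then the conclusions of Theorem \ref{thm:main} hold.
\end{prop}
\begin{proof}
The inequality $J_n(u^n)\le J_n(u^{n-1})$ is (\ref{eqn:step}) for the sequence $u^n$, with $\beta=\alpha_0$ and $g^n=0$. By (\ref{eqn:pos}), $E(u^n)$ and $\eps\|u^n-u^{n-1}\|^2/\tau$ are bounded. Hence $\inf J_n\le J_n(u^{n-1})\le C$.

Let $z$ minimize $J_n$ over $H^1$. By Remark \ref{rmk:exist}, $z\in\cK$ and $\|w(z)\|^2\le C\eps/\tau$. As in Lemma \ref{lem:stab}, $\eps\|\nabla^2z\|^2\le C\eps^{-2}$.

Let $I_hz\in U_h$ be the interpolant of Chen and Nochetto \cite{CN}, whose nodal values are averages of $z$ over balls centered at the nodes. Then $I_hz\in\cK$ and
$$\|z-I_hz\|+h\|\nabla(z-I_hz)\|\le Ch^2\|\nabla^2z\|.$$
Since $z$ is a critical point of $J_n$ and $h\le\eps$,
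$$J_n(u^n)-J_n(z)\le J_n(I_hz)-J_n(z)\le C\|z-I_hz\|_\eps^2\le Ch^2/\eps^2.$$
So (\ref{eqn:scheme}) holds with $\kappa=Ch^2/\eps^2=o(\tau)$.
\end{proof}

\begin{prop}\label{prop:sharp}
Let $\tau\to0$ with $\tau\ge\lambda_0\eps$ for some $\lambda_0>0$. For every $W$ as in Section 2.1 and every formula satisfying (\ref{eqn:coef}), there are initial data of bounded energy for which the conclusion of Theorem \ref{thm:main} fails with $\kappa=0$.
\end{prop}
\begin{proof}
Let $u_0$ equal $a_2$ in a ball of radius $r$ and $a_1$ outside, and let $u^0$ be a recovery sequence. Remark \ref{rmk:exist} still applies, and (\ref{eqn:step}) holds for $u^n$ with $\beta=\alpha_0$ and $g^n=0$. Sum it from $n=2$ to $N$, and add and subtract the quadratic term for $n=1$. By (\ref{eqn:pos}),
$$E(u^N)\le E(u^1)+\frac{\alpha_0\eps}{2\tau}\|u^1-u^0\|^2=J_1(u^1)\le J_1(a_1)\le\frac{Cr^d}{\lambda_0}+o(1)$$
for all $N\ge1$, with $C$ independent of $r$. Hence any limit satisfies $F_{u(t)}(\Omega)\le Cr^d/\lambda_0$ for $t>0$.

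If $u(t)\to u_0$ in $L^1$ as $t\to0$, lower semicontinuity gives $\sigma_{12}\cH^{d-1}(\partial B_r)\le Cr^d/\lambda_0$. This is false for small $r$.
\end{proof}

\begin{rmk}
The lower restriction $\tau\gg\eps^2$ is what makes the iterates almost minimal on scales much larger than $\eps$. We do not claim that it is necessary for a given potential, and our argument gives no information when $\tau\le C\eps^2$.
\end{rmk}

\begin{thebibliography}{99}
\bibitem{Al1} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem{Al2} W.~K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986), 1--28.
\bibitem{Ba} S. Baldo, \emph{Minimal interface criterion for phase transitions in mixtures of Cahn-Hilliard fluids}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 67--90.
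\bibitem{Be} F. Bethuel, \emph{Asymptotics for two-dimensional vectorial Allen-Cahn systems}, arXiv:2003.10189.
\bibitem{Br} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem{BR} L. Bronsard and F. Reitich, \emph{On three-phase boundary motion and the singular limit of a vector-valued Ginzburg-Landau equation}, Arch. Rational Mech. Anal. 124 (1993), 355--379.
\bibitem{CN} Z. Chen and R.~H. Nochetto, \emph{Residual type a posteriori error estimates for elliptic obstacle problems}, Numer. Math. 84 (2000), 527--548.
\bibitem{CLPW} X. Cheng, D. Li, K. Promislow and B. Wetton, \emph{Asymptotic behaviour of time stepping methods for phase field models}, arXiv:1905.02299.
\bibitem{DFWW} Z. Dai, H. Fu, H. Wang and W. Wang, \emph{Asymptotics for two-dimensional parabolic vectorial Allen-Cahn systems}, arXiv:2609.27596.
\bibitem{DGS} D. De Gennaro and S. Stuvard, \emph{The Brakke-BV structure of flat flows}, arXiv:2610.15511.
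\bibitem{DPP} G. De Philippis and A. Pigati, \emph{Michael-Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds}, preprint.
\bibitem{FP} X. Feng and A. Prohl, \emph{Numerical analysis of the Allen-Cahn equation and approximation for mean curvature flows}, Numer. Math. 94 (2003), 33--65.
\bibitem{FT} B. Firester and R. Tsiamis, \emph{The anisotropic Michael-Simon inequality}, arXiv:2608.31164.
\bibitem{FM} J. Fischer and A. Marveggio, \emph{Quantitative convergence of the vectorial Allen-Cahn equation towards multiphase mean curvature flow}, arXiv:2203.17143.
\bibitem{GR} L. Gennaioli and F. Rindler, \emph{Concentration phenomena and the Vanishing Mass Conjecture}, arXiv:2608.20899.
\bibitem{HT} J.~E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory}, Calc. Var. Partial Differential Equations 10 (2000), 49--84.
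\bibitem{Il} T. Ilmanen, \emph{Convergence of the Allen-Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. 38 (1993), 417--461.
\bibitem{KT} L. Kim and Y. Tonegawa, \emph{On the mean curvature flow of grain boundaries}, Ann. Inst. Fourier 67 (2017), 43--142.
\bibitem{LO} T. Laux and F. Otto, \emph{Brakke's inequality for the thresholding scheme}, Calc. Var. Partial Differential Equations 59 (2020), Paper 39.
\bibitem{LS} T. Laux and T.~M. Simon, \emph{Convergence of the Allen-Cahn equation to multiphase mean curvature flow}, Comm. Pure Appl. Math. 71 (2018), 1597--1647.
\bibitem{LT} T. Laux and K. Takasao, \emph{Convergence of a vector-valued Allen-Cahn system to Brakke's multiphase mean curvature flow}, arXiv:2608.26842.
\bibitem{MP} D. Matthes and S. Plazotta, \emph{A variational formulation of the BDF2 method for metric gradient flows}, ESAIM Math. Model. Numer. Anal. 53 (2019), 145--172.
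\bibitem{MR} L. Mugnai and M. R\"oger, \emph{The Allen-Cahn action functional in higher dimensions}, Interfaces Free Bound. 10 (2008), 45--78.
\bibitem{NV} R.~H. Nochetto and C. Verdi, \emph{Convergence past singularities for a fully discrete approximation of curvature-driven interfaces}, SIAM J. Numer. Anal. 34 (1997), 490--512.
\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.
\bibitem{ST} S. Stuvard and Y. Tonegawa, \emph{On the existence of canonical multi-phase Brakke flows}, arXiv:2109.14415.
\bibitem{Ta} K. Tashiro, \emph{Time-global existence of generalized BV flow via the Allen-Cahn equation}, arXiv:2312.14442.
\bibitem{To} Y. Tonegawa, \emph{Integrality of varifolds in the singular limit of reaction-diffusion equations}, Hiroshima Math. J. 33 (2003), 323--341.
\bibitem{Vi1} C. Villani, \emph{Topics in optimal transportation}, American Mathematical Society, 2003.
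\bibitem{Vi2} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.
\end{thebibliography}

\end{document}
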